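\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\om}{\omega}
\newcommand{\su}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\G}{\mathsf G}
\newcommand{\lex}{<_{\mathrm{lex}}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\title[Strong colorings over towers]{Strong colorings over towers and Galvin's conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 03E02, 03E17. Secondary: 03E35, 03E50}
\keywords{Strong coloring, Galvin's conjecture, tower, oscillation, Martin's Axiom}

\begin{document}

\begin{abstract}
Galvin's conjecture in dimension $d$ says that every coloring of $[\R]^d$ by finitely many colors takes at most $d!\,(d-1)!$ values on some homeomorphic copy of $\Q$. It is a theorem for $d=2$, and it was known to fail when $2^{\aleph_0}\le\aleph_{d-2}$.

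We prove in ZFC that every tower $T\su\mathcal P(\om)$ satisfies
\[
T\nrightarrow[\Q]^3_\om,
\]
and that the truth of the three-dimensional conjecture for a set of reals depends only on the cardinality of the set. It follows that if there is a tower of size $2^{\aleph_0}$, then Galvin's conjecture fails in every dimension $d\ge3$.

So Martin's Axiom and the Proper Forcing Axiom refute the conjecture in dimension three, and no lower bound on the continuum implies it, even with large cardinals. We also obtain $\mathfrak b\nrightarrow[\om_1]^3_\om$ in ZFC.
\end{abstract}

\maketitle

\section{Introduction}

Sierpi\'nski colored a pair of reals according to whether the usual order agrees on it with a fixed well-ordering. Both colors appear on every set homeomorphic to $\Q$. For $d$-element sets one can also compare the distances between neighbors, and this gives
\[
t_d=d!\,(d-1)!
\]
unavoidable colors. Galvin's conjecture asserts that no coloring does better.

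A set of reals is \emph{crowded} if it is nonempty and has no isolated points. The countable crowded sets are exactly the copies of $\Q$, and every crowded set contains one. So the two notions are interchangeable in the next definition.

\begin{definition}
Let $X$ be a set of reals and $2\le d<\om$.
\begin{enumerate}
\item $\G_d(X)$ asserts that for every $k<\om$ and $f:[X]^d\to k$ there is a crowded $Y\su X$ such that $f$ takes at most $t_d$ values on $[Y]^d$. \emph{Galvin's conjecture in dimension $d$} is $\G_d(\R)$.
\item The symbol
\[
X\nrightarrow[\Q]^d_\om
\]
asserts that some $f:[X]^d\to\om$ takes every value on $[Y]^d$ for every crowded $Y\su X$.
\end{enumerate}
\end{definition}

As usual, $\kappa\nrightarrow[\om_1]^d_\om$ means that some $f:[\kappa]^d\to\om$ takes every value on $[Y]^d$ for every uncountable $Y\su\kappa$.

The conjecture is true for $d=2$. For larger $d$ it requires $2^{\aleph_0}\ge\aleph_{d-1}$. This left open whether cardinality is the only obstruction: does $\G_d(\R)$ hold once the continuum is large enough, perhaps with the help of large cardinals or forcing axioms? We show that it does not, for any $d\ge3$. The new obstruction is a long tower.

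\begin{definition}
For $x,y\su\om$ write $x\subset^*y$ if $x\sm y$ is finite and $y\sm x$ is infinite. A \emph{tower} is a subset of $\mathcal P(\om)$ which is well-ordered by $\subset^*$. No maximality is required.
\end{definition}

We identify $\mathcal P(\om)$ with $2^\om$ and with the Cantor set, so towers are sets of reals. Our main result, Theorem~\ref{main}, says that $\G_d(X)$ fails for all $d\ge3$ whenever $|X|$ is at most the size of some tower.

\section{A brief history of Galvin's conjecture}

Galvin posed the problem in the 1970s. Baumgartner \cite{Ba} showed that it cannot be solved inside a countable set, by proving $\Q\nrightarrow[\Q]^2_\om$. Raghavan and Todor\v cevi\'c \cite{RT1} proved $\G_2(\R)$ from a Woodin cardinal or a strongly compact cardinal. Eisworth \cite{Ei} weakened the hypothesis, and Inamdar \cite{In} gave a proof in ZFC.

In higher dimensions, Shelah \cite{Sh} started from an Erd\H os cardinal and forced a large continuum on which every finite coloring reduces, on an uncountable set, to a number of colors that depends only on the dimension. In the other direction, Raghavan and Todor\v cevi\'c \cite{RT2} proved that
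\[
2^{\aleph_0}=\aleph_n\quad\Longrightarrow\quad\R\nrightarrow[\Q]^{n+2}_\om .
\]
This is the closest earlier result. It refutes $\G_3(\R)$ under the Continuum Hypothesis, and it says nothing in any dimension once $2^{\aleph_0}>\aleph_\om$. We know of no earlier failure of $\G_d(\R)$ with $2^{\aleph_0}\ge\aleph_{d-1}$.

For uncountable sets, Todor\v cevi\'c \cite{To2} proved $\om_2\nrightarrow[\om_1]^3_\om$ in ZFC. Todor\v cevi\'c and Zhang \cite{TZ} recently proved $\om_3\nrightarrow[\om_1]^4_\om$, and asked about $\om_n\nrightarrow[\om_1]^{n+1}_\om$ for larger $n$.

We take a point of view from the work of Chen-Mertens, Kojman and Stepr\=ans \cite{CKS} on strong colorings over partitions: a coloring is tested on the cells of a fixed partition, and Galvin's conjecture is a positive relation of this kind (Fact~\ref{over}). The coloring of Theorem~\ref{tower} can be written in a form that resembles their device of letting a color be a function $\zeta$ from cells to colors, which is then evaluated at a cell. Here each pair from a tower receives such a function, and the third point of a triple supplies the cell.

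Our coloring is an oscillation in the sense of Todor\v cevi\'c \cite{To1}. A different oscillation of three reals was used by Veli\v ckovi\'c and Woodin \cite{VW}. The idea of raising the color by one when a point is exchanged for a nearby point comes from \cite{Ba} and \cite{RT2}. Those arguments use finite sets of points obtained from a bound on the cardinality. We use no such bound.

\section{Galvin's conjecture over a partition}

For distinct $x,y\in2^\om$ let $\Delta(x,y)$ be the least place where they differ, and let $\lex$ be the lexicographic order. The first fact allows us to work in $2^\om$.

\begin{fact}\label{cantor}
There is an injection $\iota:\R\to2^\om$ such that $\G_d(X)$ implies $\G_d(\iota[X])$ for all $X\su\R$ and all $d$.
\end{fact}

\begin{proof}
Let $\iota$ embed the rationals and the irrationals homeomorphically into disjoint clopen subsets of $2^\om$. It suffices to show that $\iota[Y]$ has a crowded subset whenever $Y$ is crowded. If $Y\cap\Q$ is dense in $Y$, then it is crowded. Otherwise $Y\sm\overline{Y\cap\Q}$ is a crowded set of irrationals. In both cases $\iota$ maps a crowded subset of $Y$ homeomorphically.
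\end{proof}

For the rest of this section, fix $X\su2^\om$ and a well-ordering $\prec$ of $X$.

\begin{definition}
A crowded $Y\su X$ is \emph{balanced} if for every $y\in Y$, every nonempty relatively open subset of $Y$ contains a point $z\succ y$.
\end{definition}

Nonempty relatively open subsets of a balanced set are balanced.

\begin{lemma}\label{balanced}
Every crowded $Y\su X$ has a balanced subset.
\end{lemma}

\begin{proof}
For a nonempty relatively open $U\su Y$, let $I(U)$ be the least $\prec$-initial segment of $X$ containing $U$. Choose such a set $Z$ for which $I(Z)$ is minimal. Let $y\in Z$ and let $U\su Z$ be nonempty and relatively open. Then $U\sm\{y\}$ is nonempty and relatively open, so $I(U\sm\{y\})=I(Z)$. As $y\in I(Z)$, some $z\in U\sm\{y\}$ satisfies $y\prec z$.
\end{proof}

\begin{definition}
Let $s=\{s_1\lex\dots\lex s_d\}\in[X]^d$. The \emph{type} $p_d(s)$ consists of two linear orders:
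\begin{enumerate}
\item the order on $\{1,\dots,d\}$ induced by $\prec$;
\item the order on $\{1,\dots,d-1\}$ induced by the numbers $\Delta(s_i,s_{i+1})$, with ties broken by the index.
\end{enumerate}
Thus $p_d$ partitions $[X]^d$ into $t_d$ cells.
\end{definition}

The next lemma is the familiar lower bound behind the conjecture.

\begin{lemma}\label{types}
If $Y$ is balanced, then $[Y]^d$ meets every cell of $p_d$.
\end{lemma}

\begin{proof}
Given a linear order on $\{1,\dots,d-1\}$, we find pairwise incomparable finite sequences $\sigma_1\lex\dots\lex\sigma_d$, each with an extension in $Y$, such that the numbers $\Delta(\sigma_i,\sigma_{i+1})$ are distinct and appear in the given order.

Use induction on $d$, the case $d=1$ being trivial. Let $i$ be the last index in the given order. The induction hypothesis, applied to the remaining indices, gives $d-1$ sequences. Since $Y$ is crowded, the $i$th of them has two incomparable extensions which extend to points of $Y$ and which split above all levels used so far. Replace it by these two.

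Since $Y$ is balanced, we can now choose points of $Y$ extending $\sigma_1,\dots,\sigma_d$ in any prescribed $\prec$-order.
\end{proof}

Say that a coloring $f$ of $[X]^d$ is \emph{canonical on $Y$} if it is constant on $[Y]^d\cap p_d^{-1}(\tau)$ for every type $\tau$.

\begin{fact}\label{over}
$\G_d(X)$ holds if and only if every coloring of $[X]^d$ by finitely many colors is canonical on some balanced set.
\end{fact}

\begin{proof}
A coloring which is canonical on $Y$ takes at most $t_d$ values there. Conversely, given $f$, apply $\G_d(X)$ to the coloring $s\mapsto(p_d(s),f(s))$, and shrink the resulting set to a balanced $Y$. All $t_d$ types occur in $Y$, so each of them occurs with only one value of $f$.
\end{proof}

\begin{lemma}\label{down}
If $d>3$, then $\G_d(X)$ implies $\G_3(X)$.
\end{lemma}

\begin{proof}
Let $f$ be a coloring of $[X]^3$ by finitely many colors. For $s\in[X]^d$ let $f'(s)$ be the $f$-color of the three $\prec$-least members of $s$. Fix a balanced $Y$ on which $f'$ is canonical, and a finite sequence $\sigma$ such that both sets
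\[
Y_j=\{y\in Y: y\text{ extends }\sigma^\frown j\}\qquad(j<2)
\]
are nonempty. We claim that $f$ is canonical on $Y_0$.

Let $u,u'\in[Y_0]^3$ have the same type. Choose $v\in[Y_1]^{d-3}$ which is $\prec$-above $u\cup u'$ and whose members agree with each other beyond all the splitting levels of $u$ and of $u'$. In each of $u\cup v$ and $u'\cup v$, the lowest splitting level separates the triple from $v$. The two levels of the triple come next, and the levels of $v$ come last. So the two sets have the same type, and
\[
f(u)=f'(u\cup v)=f'(u'\cup v)=f(u').\qedhere
\]
\end{proof}

\section{Valid relations in ZFC}

\subsection{A strong coloring of a tower}

We count the steps of a descent which visits the three sets $x\sm y$, $z\sm x$ and $y\sm z$ cyclically.

\begin{definition}
For $x,y,z\su\om$ define $o_n(x,y,z)$ by recursion on $n<\om$:
\[
o_n(x,y,z)=
\begin{cases}
0&\text{if }(x\sm y)\cap n=\emptyset,\\
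1+o_k(z,x,y)&\text{if }k=\max\bigl((x\sm y)\cap n\bigr).
\end{cases}
\]
For $x\subset^*y$ let $m(x,y)$ be the least $m$ such that $x\sm y\su m$. Define $\zeta_{x,y}:\mathcal P(m(x,y))\to\om$ by $\zeta_{x,y}(u)=o_{m(x,y)}(x,y,u)$, and put
\[
o(x,y,z)=\zeta_{x,y}\bigl(z\cap m(x,y)\bigr).
\]
\end{definition}

By induction, $o_n(x,y,z)$ depends only on $x\cap n$, $y\cap n$ and $z\cap n$. Also, for $n\ge m(x,y)$ the set $(x\sm y)\cap n$ does not depend on $n$. Therefore
\begin{equation}\label{stable}
o(x,y,z)=o_n(x,y,z)\quad\text{for all }n\ge m(x,y).
\end{equation}

\begin{lemma}\label{step}
Suppose that $w\subset^*x\subset^*y$ and $m(w,x)<m(x,y)$. If $z$ agrees with $w$ below $m(x,y)$, then
\[
o(x,y,z)=o(w,x,y)+1.
\]
\end{lemma}

\begin{proof}
Since $m(x,y)>0$, the set $x\sm y$ is nonempty, and its maximum is $k=m(x,y)-1$. By hypothesis $k\ge m(w,x)$ and $z\cap k=w\cap k$. So by \eqref{stable},
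\[
o(x,y,z)=1+o_k(z,x,y)=1+o_k(w,x,y)=1+o(w,x,y).\qedhere
\]
\end{proof}

To apply the lemma repeatedly we need $m$ to keep growing. This is where the tower is used: a late point which imitates an early one must omit a large member of the point in between.

\begin{theorem}\label{tower}
Every tower $T$ satisfies $T\nrightarrow[\Q]^3_\om$. Moreover, let $p_3$ be defined from the well-ordering $\subset^*$. There is $c:[T]^3\to\om$ which takes every value on $[Y]^3\cap p_3^{-1}(\tau)$, for every crowded $Y\su T$ and each of the twelve types $\tau$.
\end{theorem}

\begin{proof}
Fix $g:\om\to\om$ which takes each value infinitely often. For $x\subset^*y\subset^*z$ in $T$ let
\[
c(\{x,y,z\})=g\bigl(\lfloor o(x,y,z)/3\rfloor\bigr).
\]

Let $Y$ and $\tau$ be given. By Lemma~\ref{balanced} we may assume that $Y$ is balanced. By Lemma~\ref{types} there are $x_0\subset^*x_1\subset^*x_2$ in $Y$ which form a triple of type $\tau$. Fix $L$ above the splitting levels of this triple.

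We extend the triple to a $\subset^*$-increasing sequence $\langle x_i:i<\om\rangle$ in $Y$, writing $m_i=m(x_i,x_{i+1})$. Suppose that $x_i,x_{i+1},x_{i+2}$ have been chosen. The set $x_{i+2}\sm x_i$ is infinite, so it has a member
\[
k\ge\max\{L,m_{i+1}\}.
\]
Since $Y$ is balanced, there is $x_{i+3}\in Y$ such that
\[
x_{i+2}\subset^*x_{i+3}\quad\text{and}\quad x_{i+3}\cap(k+1)=x_i\cap(k+1).
\]
Then $k\in x_{i+2}\sm x_{i+3}$, so $m_{i+2}>k\ge m_{i+1}$.

Thus $m_1<m_2<\cdots$, and $x_{i+3}$ agrees with $x_i$ below $m_{i+1}$ for every $i$. By Lemma~\ref{step}, for every $i\ge1$,
\begin{equation}\label{plusone}
o(x_{i+1},x_{i+2},x_{i+3})=o(x_i,x_{i+1},x_{i+2})+1.
\end{equation}

Since $x_{i+3}$ also agrees with $x_i$ below $L$, each triple $\{x_{3j},x_{3j+1},x_{3j+2}\}$ has type $\tau$. By \eqref{plusone}, for $j\ge1$ the number $\lfloor o(x_{3j},x_{3j+1},x_{3j+2})/3\rfloor$ grows by exactly one when $j$ does. These numbers therefore form a final segment of $\om$, and $g$ maps that segment onto $\om$.
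\end{proof}

Recall that there is a sequence of length $\mathfrak b$ in $\om^\om$ which is strictly increasing under eventual domination. Any such sequence gives a tower of the same length: replace each function $h$ by $\{(n,k):k<h(n)\}$, and identify $\om\times\om$ with $\om$.

\begin{corollary}\label{uncountable}
If there is a tower of size $\kappa$, then $\kappa\nrightarrow[\om_1]^3_\om$. In particular,
\[
\mathfrak b\nrightarrow[\om_1]^3_\om .
\]
\end{corollary}

\begin{proof}
Every uncountable set of reals has a crowded subset. Apply Theorem~\ref{tower}.
\end{proof}

\subsection{Dependence on cardinality alone}

An arbitrary injection of $\R$ into a tower may send a crowded set to a discrete one. So Theorem~\ref{tower} does not transfer to $\R$ directly. The next lemma shows that one additional bit of color detects when this happens.

\begin{lemma}\label{bit}
Let $\prec$ well-order $X\su2^\om$, and let $a:X\to2^\om$ be injective. For $x\prec y\prec z$ define
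\[
e(\{x,y,z\})=
\begin{cases}
1&\text{if }\Delta(a(x),a(z))>\Delta(x,y),\\
0&\text{otherwise.}
\end{cases}
\]
If $Y\su X$ is balanced and $e$ is canonical on $Y$, then $a[Y]$ is crowded.
\end{lemma}

\begin{proof}
Suppose that $x\in Y$ and $a(x)$ is isolated in $a[Y]$. Fix $N$ such that $\Delta(a(x),a(z))\le N$ for all $z\in Y\sm\{x\}$. Since $Y$ is balanced, there are $y,z\in Y$ with
\[
x\prec y\prec z\quad\text{and}\quad N\le\Delta(x,y)<\Delta(x,z).
\]
Then $e(\{x,y,z\})=0$. We shall find a triple in $Y$ of the same type on which $e$ is $1$.

Let $n=\Delta(x,y)$. Let $U$ and $V$ be the sets of points of $Y$ which agree below $n+1$ with $x$ and with $y$, respectively. Note that $x,z\in U$. Consider triples $u\prec v\prec u'$ with $u,u'\in U$ and $v\in V$. In each of them $v$ splits off first, and always on the same side. So the type of such a triple is determined by whether $u\lex u'$.

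Put $r=2^{n+1}$. As $U$ is crowded, it has pairwise disjoint nonempty relatively open subsets $U_0,\dots,U_r$ such that for $i<j$, the points of $U_i$ compare lexicographically with the points of $U_j$ as $x$ compares with $z$. As $Y$ is balanced, we can choose
\[
u_0\prec v_0\prec u_1\prec v_1\prec\dots\prec v_{r-1}\prec u_r
\]
with $u_i\in U_i$ and $v_i\in V$.

There are only $r$ subsets of $n+1$, so for some $i<j$ the sets $a(u_i)$ and $a(u_j)$ agree below $n+1$. Hence
\[
\Delta(a(u_i),a(u_j))>n=\Delta(u_i,v_i).
\]
So $\{u_i,v_i,u_j\}$ has the type of $\{x,y,z\}$ and has $e$-color $1$. This contradicts the assumption that $e$ is canonical on $Y$.
\end{proof}

\begin{theorem}\label{cardinality}
Let $X$ and $X'$ be sets of reals, with $X'$ uncountable and $|X|\le|X'|$. Then $\G_3(X)$ implies $\G_3(X')$.
\end{theorem}

\begin{proof}
By Fact~\ref{cantor} we may assume that $X\su2^\om$. The set $X'\sm\Q$ has the same cardinality as $X'$ and embeds into $2^\om$, and $\G_3$ passes from a set to its supersets. So we may also assume that $X'\su2^\om$.

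Fix a well-ordering of $X$ and an injection $a:X\to X'$, and let $e$ be as in Lemma~\ref{bit}. Let $f$ be a coloring of $[X']^3$ by finitely many colors. By Fact~\ref{over}, the coloring
\[
s\mapsto\bigl(e(s),f(a[s])\bigr)
\]
of $[X]^3$ is canonical on some balanced $Y$. Then $f$ takes at most twelve values on $[a[Y]]^3$, and $a[Y]$ is crowded by Lemma~\ref{bit}.
\end{proof}

\section{The failure of the conjecture}

\begin{theorem}\label{main}
Suppose that $X$ is a set of reals and that there is a tower of size at least $|X|$. Then $\G_d(X)$ fails for every $d\ge3$.
\end{theorem}

\begin{proof}
Let $T$ be a tower with $|X|\le|T|$. Since there is a tower of size $\mathfrak b$, we may take $T$ to be uncountable.

Suppose that $\G_d(X)$ holds for some $d\ge3$. Then $\G_d(\iota[X])$ holds by Fact~\ref{cantor}, so $\G_3(\iota[X])$ holds by Lemma~\ref{down}. Theorem~\ref{cardinality} now gives $\G_3(T)$. But the coloring of Theorem~\ref{tower}, reduced modulo $13$, takes thirteen values on every crowded subset of $T$. Since $t_3=12$, this is a contradiction.
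\end{proof}

In ZFC, then, the conjecture fails in all dimensions $d\ge3$ for every set of reals of size at most $\mathfrak b$.

\begin{corollary}\label{MA}
If $\mathfrak b=2^{\aleph_0}$, then $\G_d(\R)$ fails for every $d\ge3$, and
\[
2^{\aleph_0}\nrightarrow[\om_1]^3_\om .
\]
In particular this is so under Martin's Axiom, whatever the size of the continuum, and under the Proper Forcing Axiom.
\end{corollary}

\begin{proof}
There is a tower of size $\mathfrak b$, so Theorem~\ref{main} and Corollary~\ref{uncountable} apply. The Proper Forcing Axiom implies Martin's Axiom, which implies $\mathfrak b=2^{\aleph_0}$.
\end{proof}

\begin{corollary}\label{anyvalue}
For every infinite cardinal $\kappa$ with $\kappa^{\aleph_0}=\kappa$, there is a ccc poset of size $\kappa$ which forces that $2^{\aleph_0}=\kappa$ and that $\G_d(\R)$ fails for every $d\ge3$.
\end{corollary}

\begin{proof}
Take the finite support iteration of Hechler forcing of length $\kappa$. It is ccc, has a dense subset of size $\kappa$, and forces $2^{\aleph_0}=\kappa$. The Hechler reals form a sequence of length $\kappa$ which is strictly increasing under eventual domination. So there is a tower of size $\kappa$ in the extension, and Theorem~\ref{main} applies.
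\end{proof}

Forcing of size $\kappa$ preserves the measurable, Woodin and supercompact cardinals above $\kappa$; see \cite{LS,HW}. So no lower bound on the continuum implies $\G_3(\R)$, even in the presence of such cardinals.

\section{Concluding remarks and open questions}

In dimension two, Galvin's conjecture holds for the real line in every model of ZFC. From dimension three on, it is sensitive both to the size of the continuum and to the lengths of towers. In particular, Shelah's model \cite{Sh} contains no tower of size continuum, by Corollary~\ref{uncountable}. The same corollary gives $\om_n\nrightarrow[\om_1]^{n+1}_\om$ for $n\ge2$ whenever there is a tower of size $\aleph_n$. In that case the exponent $3$ suffices.

On a tower we obtained infinitely many unavoidable colors. On $\R$ we obtained thirteen. This refutes the conjecture, but we have not excluded a larger finite bound.

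\begin{question}
Does Martin's Axiom imply $\R\nrightarrow[\Q]^3_\om$?
\end{question}

By \cite{RT2}, the least value of the continuum at which $\G_3(\R)$ could hold is $\aleph_2$.

\begin{question}
Is $\G_3(\R)$ consistent with $2^{\aleph_0}=\aleph_2$?
\end{question}

By Theorem~\ref{main}, such a model would contain no tower of size $\aleph_2$.

\begin{question}
For $d>3$, does the truth of $\G_d(X)$ depend only on the cardinality of $X$?
\end{question}

\end{document}
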